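\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\kc}{{\mathcal C}}
\newcommand{\ke}{{\mathcal E}}
\newcommand{\ki}{{\mathcal I}}
\newcommand{\ko}{{\mathcal O}}
\newcommand{\kp}{{\mathcal P}}
\newcommand{\kr}{{\mathcal R}}
\newcommand{\IA}{{\mathbb A}}
\newcommand{\IC}{{\mathbb C}}
\newcommand{\IP}{{\mathbb P}}
\newcommand{\IQ}{{\mathbb Q}}
\newcommand{\IZ}{{\mathbb Z}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\Hilbn}{{\rm Hilb}^n(\IA^2_\IC)}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Coeff}{Coeff}

\begin{document}
\title[Cup Product in Cobordism]{Class Functions and the Cup Product on the
Cobordism of Hilbert Schemes and Symplectic Resolutions}
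\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To a finite group $G\subset\Sp(V)$ we attach a graded lattice $\kc(G)$ of class
functions. We show that there is a ring isomorphism
$\kc(G)\otimes E^*\lra E^*(X)$ for every projective symplectic resolution $X$
of $V/G$ and every complex oriented cohomology theory $E$. For symmetric groups
and integral cohomology this is a theorem of Lehn and Sorger. The independence
of the formal group law persists for Hilbert schemes of simply connected
projective surfaces with $p_g=0$ and fails for the Hilbert square of a K3
surface.
\end{abstract}

\maketitle

\section{Introduction}

This paper compares the characters of a finite symplectic group with the
generalized cohomology of a resolution of its quotient singularity. Let
$(V,\omega)$ be a complex symplectic vector space of dimension $2n$ and
$G\subset\Sp(V)$ a finite group. For $g\in G$ put
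$$N_g={\rm im}(1-g),\qquad \deg(g)=\tfrac12\dim N_g,\qquad
\mu(g)=\sqrt{\det(1-g\,|\,N_g)}>0.$$
As in \cite{LS}, the complex class functions on $G$ carry a graded version of
convolution, the cup product (equation (\ref{eq:Cup})). Let $\kr(G)$ be the group
of virtual characters, and define $\kc(G)=\bigoplus_d\kc(G)(d)$ by
$$\kc(G)(d)=\Big\{\sum_{\deg(g)=d}\frac{\chi(g)}{\mu(g)}\,g\ \Big|\
\chi\in\kr(G),\ \chi(h)=0\text{ whenever }\deg(h)<d\Big\}.$$
We place $\kc(G)(d)$ in cohomological degree $2d$. For $S_n$ acting on
$(\IC^2)^n$ this gives exactly the integer valued class functions (Proposition
\ref{pr:Sn}).

By a complex oriented theory we mean a homotopy commutative ring spectrum $E$
with a ring map $MU\to E$. Examples are integral cohomology, $K$-theory,
elliptic cohomology and complex cobordism itself. We write $E^*$ for the
coefficient ring. Our main result is the following.

\begin{theorem}\label{th:Main}---
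Let $X\to V/G$ be a projective symplectic resolution. Then $\kc(G)$ is closed
under the cup product, and for every complex oriented theory $E$ there is an
isomorphism of graded $E^*$-algebras, natural in $E$,
$$\kc(G)\otimes_\IZ E^*\lra E^*(X).$$
In particular, $H^*(X;\IZ)$ and $K(X)$ are both isomorphic to the ring $\kc(G)$.
For $X=\Hilbn$ the isomorphism can be chosen so that the homogeneous components
of the alternating character go to the $E$-valued Chern classes of the
tautological bundle.
\end{theorem}

The case $G=S_n$, $E=H\IZ$ is the main theorem of Lehn and Sorger \cite{LS}; see
also Vasserot \cite{Vasserot}. With complex coefficients it was extended to wreath
products by Etingof and Ginzburg \cite{EG} and to all symplectic resolutions
by Ginzburg and Kaledin \cite{GK}. An equivariant version is due to Bonnaf\'e and
Shan \cite{BS}. Theorem \ref{th:Main} restores the integral coefficients of
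\cite{LS} for all groups and passes from ordinary cohomology to all complex
oriented theories. The integer valued class functions, studied for wreath
products by Wang \cite{Wang}, give the wrong ring in general, and orientability
cannot be dropped (Remark \ref{re:Sharp}).

For Hilbert schemes of projective surfaces, integral bases and generators were
found by Qin and Wang \cite{QW}, Markman \cite{Markman} and Totaro
\cite{Totaro}. The lattice for wreath products could also be extracted from
\cite{QW}. McGerty and Nevins \cite{MN} gave generators for the oriented
cohomology of quiver varieties, and Boissi\`ere \cite{Boissiere} studied the
rational $K$-theory of $\Hilbn$.

The point here is that the \emph{relations} do not depend on the formal group
law. The resulting map $K(X)\to H^*(X;\IZ)$ is not the Chern character; it
resembles the exceptional isomorphism for permutohedral varieties in \cite{BEST}.
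One may ask whether the Hilbert schemes $S^{[n]}$ of projective surfaces, whose
rational cohomology rings are known \cite{LS2,LiShi}, have the same property.

\begin{theorem}\label{th:Surfaces}---
Let $S$ be a simply connected smooth projective surface.
\begin{enumerate}
\item If $p_g(S)=0$, then $H^*(S^{[n]};\IZ)\otimes E^*\cong E^*(S^{[n]})$ as
graded $E^*$-algebras, for all $n$ and all complex oriented theories $E$.
\item If $S$ is a K3 surface, the rings $H^*(S^{[2]};\IZ)$ and $K(S^{[2]})$ are
not isomorphic.
\end{enumerate}
\end{theorem}

We identify the lattice by means of Hochschild cohomology, a tool used for the
complex statement in \cite{EG,GK}. To pass to cobordism we show that the
relations among the tautological Chern classes are invariant under a change of
coordinate on the formal line. For $\Hilbn$ this comes down to one commutator of
differential operators. For projective surfaces it follows from Moreira's Virasoro
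constraints \cite{Moreira}; the link between such constraints and the invariance
of ideals of relations appears in \cite{LM}.

\section{The cup product on class functions}

Since $N_{gh}\subset N_g+N_h$, the degree defines a filtration of the group
algebra $\IC[G]$. The product of the associated graded algebra is
\begin{equation}\label{eq:Cup}
g\cup h=\begin{cases}gh&\text{if $\deg(gh)=\deg(g)+\deg(h)$,}\\
0&\text{otherwise.}\end{cases}
\end{equation}
We identify a class function $f$ with $\sum_gf(g)g$. The complex class functions
form a graded subalgebra, denoted by $\kc_\IC(G)$.

\begin{proposition}\label{pr:Sn}---
For $S_n$ acting on $(\IC^2)^n$, the lattice $\kc(S_n)$ consists of all integer
valued class functions.
\end{proposition}

\begin{proof}
A permutation $g$ of cycle type $\lambda=(1^{\alpha_1}2^{\alpha_2}\ldots)$ has
$\deg(g)=n-\ell(\lambda)$ and $\mu(g)=\prod_ii^{\alpha_i}$. Under the Frobenius
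characteristic map the monomial symmetric functions $m_\lambda$ form a basis of
$\kr(S_n)$, and
$$m_\lambda=\frac{p_\lambda}{\prod_i\alpha_i!}
+\text{a combination of the $p_\nu$ with $\ell(\nu)<\ell(\lambda)$}.$$
Hence the virtual characters vanishing in degrees less than $d$ are spanned by
the $m_\lambda$ with $\ell(\lambda)\leq n-d$. Those with $\ell(\lambda)<n-d$
vanish in degree $d$ as well. If $\ell(\lambda)=n-d$, then $m_\lambda$ takes the
value $\prod_ii^{\alpha_i}$ on the class $\lambda$ and vanishes on the other
classes of degree $d$.
\end{proof}

For $g$ of degree $d$, let $\kappa_g\in\Lambda^{2d}N_g\subset\Lambda^{2d}V$ be the
exterior product of a symplectic basis $e_1,f_1,\ldots,e_d,f_d$ of $N_g$. The
next statement accounts for the factor $\mu(g)$, which is familiar from the
multiplicative McKay correspondence for surfaces \cite{FT}.

\begin{proposition}\label{pr:Volume}---
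For all $g,h\in G$ one has
$$\mu(g)\kappa_g\wedge\mu(h)\kappa_h=
\begin{cases}\mu(gh)\kappa_{gh}&\text{if $\deg(gh)=\deg(g)+\deg(h)$,}\\
0&\text{otherwise.}\end{cases}$$
\end{proposition}

\begin{proof}
If $N_g\cap N_h\neq0$, the left hand side vanishes and the degrees do not add.
Assume that $N_g\cap N_h=0$ and put $N=N_g+N_h$.

As $G$ lies in a maximal compact subgroup of $\Sp(V)$, it preserves a quaternionic
Hermitian structure compatible with $\omega$. The spaces $N_g$, $N_h$, $N$ are
quaternionic subspaces. Their quaternionic orthonormal bases give complex bases
which are both unitary and symplectic. In such bases the addition map
$\iota:N_g\oplus N_h\to N$ is the complex form of an invertible quaternionic
matrix, so its determinant $\nu$ is positive.

The space $N$ is stable under $g$ and $h$, and on it
$$g^{-1}(1-gh)=\iota\circ\big((g^{-1}-1)\oplus(1-h)\big)\circ\iota^*,$$
since the adjoint $\iota^*$ is the pair of orthogonal projections. Symplectic maps
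have determinant one, so
$$\det(1-gh\,|\,N)=\nu^2\mu(g)^2\mu(h)^2\neq0.$$
Thus $N_{gh}=N$ and $\mu(gh)=\nu\mu(g)\mu(h)$. Finally,
$\kappa_g\wedge\kappa_h=\nu\kappa_{gh}$ by the definition of $\nu$.
\end{proof}

\section{The cohomology of a symplectic resolution}

Let $X\to V/G$ be a projective symplectic resolution. This map is semismall, the
action of $\IC^*$ by dilations lifts to $X$, and $b_{2d}(X)$ is the number of
conjugacy classes of degree $d$ (\cite{Kaledin}). Weights refer to this action,
linear functions on $V$ having weight $1$. The symplectic form $\omega$ on $X$
has weight $2$, and the Poisson bivector $\pi$ has weight $-2$. Put
$A=\IC[V]\rtimes G$. We need three known results.

\begin{theorem}[Bezrukavnikov--Kaledin]\label{th:BK}---
There is a $\IC^*$-equivariant vector bundle $\ke$ on $X$ such that
${\rm End}(\ke)\cong A$ as graded $\IC[V]^G$-algebras and $R{\rm Hom}(\ke,-)$ is
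an equivalence between the bounded derived categories of $X$ and $A$.
\end{theorem}

\begin{proof} See \cite{BK}, and \cite{Losev} for the gradation.\end{proof}

We let a representation $W$ of $G$ correspond to the projective module
$A\otimes_{\IC[G]}W^*$. This identifies $\kr(G)$ with the Grothendieck groups of
$A$ and of $X$. The topological $K$-theory of a smooth variety or quotient stack
depends only on its dg category of perfect complexes, compatibly with the map
from algebraic $K$-theory (\cite{Blanc,HLP}). Hence the topological $K$-groups
are
\begin{equation}\label{eq:Ktop}
K^0(X)=\kr(G),\qquad K^1(X)=0.
\end{equation}

The equivalence also identifies the Hochschild homology and cohomology of $X$
with those of $A$, preserving cup and cap products, weights, and the classes of
vector bundles in $HH_0$. The class of $\chi\in\kr(G)$ in $HH_0(A)=A/[A,A]$ is
$|G|^{-1}\sum_g\chi(g)g$.

\begin{theorem}[Calaque--Rossi--Van den Bergh]\label{th:CRV}---
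The Hochschild--Kostant--Rosenberg maps, twisted by $\td(X)^{1/2}$, are
isomorphisms
$$HH^k(X)\cong\bigoplus_{p+q=k}H^q(X,\Lambda^pT_X),\qquad
HH_k(X)\cong\bigoplus_{p-q=k}H^q(X,\Omega_X^p).$$
They take the cup product to the exterior product, the cap product to
contraction, and the class of a vector bundle $F$ to $\ch(F)\td(X)^{1/2}$.
\end{theorem}

\begin{proof} See \cite{CRV}. For the last assertion apply \cite{Caldararu} to a
smooth compactification. \end{proof}

These maps commute with automorphisms of $X$ and therefore preserve weights.

\begin{theorem}\label{th:Skew}---
The Koszul resolution of $\IC[V]$ gives
\begin{align*}
HH_k(A)&=\Big(\bigoplus_g\Omega^k(V^g)\,g\Big)_G,\\
HH^k(A)&=\Big(\bigoplus_g\IC[V^g]\otimes
(\Lambda^{k-2\deg(g)}V^g\wedge\kappa_g)\,g\Big)^G.
\end{align*}
The cup product is induced by the exterior product and the multiplication in $G$.
The cap product $HH^{2n}(A)\otimes HH_{2n}(A)\to HH_0(A)$ is the evaluation of
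polyvector fields on volume forms.
\end{theorem}

\begin{proof} See \cite{GK} and, for the cup product, \cite{SW}. The last
assertion is the evaluation of Koszul cochains on Koszul chains.\end{proof}

We use all these isomorphisms as identifications. Call $x\in H^{2d}(X;\IC)$ a
\emph{leading term} if $\ch(\xi)=x+\text{(terms of higher degree)}$ for some
$\xi\in K^0(X)$.

\begin{proposition}\label{pr:Lattice}---
There is an isomorphism of graded algebras $\Theta:H^*(X;\IC)\to\kc_\IC(G)$ which
maps the leading terms of degree $2d$ onto $\kc(G)(d)$.
\end{proposition}

\begin{proof}
By Theorem \ref{th:Skew} no negative weights occur in $HH_*(A)$, and the part of
weight zero is $\kr(G)\otimes\IC\subset HH_0(A)$. Hence the part of weight zero
of the Hodge to de Rham spectral sequence of $X$ is concentrated on the diagonal.
Since $\IC^*$ acts trivially on de Rham cohomology,
$$H^*(X;\IC)=\bigoplus_dH^d(X,\Omega^d_X)_0$$
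as graded rings. We normalize by powers of $2\pi i$ so that Chern classes
correspond. Moreover, the map
$$v:\kr(G)\otimes\IC\lra H^*(X;\IC),\qquad v(\chi)=\ch(\chi)\td(X)^{1/2},$$
is bijective. For $x\in H^d(X,\Omega^d_X)_0$ let
$x^\sharp\in H^d(X,\Lambda^dT_X)\subset HH^{2d}(A)$ be its image under the
isomorphism $\Omega_X^1\cong T_X$ given by $\pi$. It has weight $-2d$, and the
map $x\mapsto x^\sharp$ is injective and multiplicative.

\medbreak\noindent{\em Claim: There is a class function $\Theta(x)$ of degree $d$
such that
$$x^\sharp=\sum_g\Theta(x)(g)\,\mu(g)\kappa_g\,g.$$}

The components of $x^\sharp$ with $\deg(g)>d$ vanish for reasons of degree. The
$\IC[V]^G$-module $H^d(X,\Lambda^dT_X)$ is supported where the fibres of the
resolution have dimension at least $d$. By semismallness this set has codimension
at least $2d$. The summand indexed by $g$ is free over $\IC[V^g]$, so the
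components with $\deg(g)<d$ vanish too. Those with $\deg(g)=d$ lie in
$\IC[V^g]\kappa_g$ and have weight $-2d$, hence are constant multiples of
$\kappa_g$. This proves the claim.

By Proposition \ref{pr:Volume} the injective map $\Theta$ is multiplicative, and
the Betti numbers of $X$ show that it is bijective.

\medbreak\noindent{\em Claim: If $v(\chi)=x\in H^{2d}(X;\IC)$, then $\chi$
vanishes in degrees less than $d$, and $\chi(g)=\pm\mu(g)\Theta(x)(g)$ for
$\deg(g)=d$, with a sign depending only on $d$.}

The class $x$ takes values in the bundle of primitive $d$-forms, because its other
components in the Lefschetz decomposition with respect to $\omega$ come from
classes of negative weight. For a primitive $d$-form one has
\begin{equation}\label{eq:Weil}
\Big(\frac{\pi^{n-d}}{(n-d)!}\wedge x^\sharp\Big)\,\lrcorner\,
\frac{\omega^n}{n!}=\pm x.
\end{equation}
Indeed, the primitive forms are an irreducible representation of the symplectic
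group, and the identity is clear for $dq_1\wedge\ldots\wedge dq_d$ in Darboux
coordinates.

We now read (\ref{eq:Weil}) in $HH_0(A)$. By Proposition \ref{pr:Volume} the ring
$HH^*(A)$ is graded by $\deg(g)$. Over an affine open subset of the smooth locus
of $V/G$, two $\ko$-linear Morita equivalences with $A$ differ by a line bundle.
After shrinking this subset, our equivalence is therefore descent along the
\'etale covering $V\to V/G$. It follows that the component of $\pi$ at $g=1$ is
the Poisson bivector $\pi_V$ of $V$, and that $\chi(1)$ is the rank of $\chi$ as
a class on $X$. Consequently
$$\frac{\pi^{n-d}}{(n-d)!}\wedge x^\sharp=
\pm\sum_{\deg(g)=d}\mu(g)\Theta(x)(g)\,\frac{\pi_V^n}{n!}\,g
+\text{terms with $\deg(g)>d$}.$$
The class $\omega^n/n!\in HH_{2n}(A)$ has weight $2n$, so it is a constant
multiple of the volume form of $V$. Hence $\chi$ vanishes in degrees less than $d$,
and $\chi(g)=\pm c\,\mu(g)\Theta(x)(g)$ in degree $d$, where $c$ is independent
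of $x$, $d$ and $g$. For $x=1$ we have $\chi(1)=1$. Thus $c=\pm1$, and the claim
follows.

\medbreak
By the claim, $v^{-1}$ maps $H^{\geq2d}(X;\IC)$ into the space of class functions
vanishing in degrees less than $d$. The two spaces have the same dimension. So
$\ch(\chi)$ begins in degree at least $2d$ if and only if $\chi$ vanishes in
degrees less than $d$, and in this case
$$\Theta(\ch_d(\chi))=\pm\sum_{\deg(g)=d}\frac{\chi(g)}{\mu(g)}\,g.$$
We conclude by (\ref{eq:Ktop}).
\end{proof}

\section{Chern classes in complex cobordism}

In this section $X$ has the homotopy type of a connected finite complex with
torsion free cohomology, concentrated in even degrees. We call $X$ \emph{split}
if the natural map $MU^*(X)\to H^*(X;\IZ)$ has a section which is a homomorphism
of graded rings. Products of split spaces are split.

\begin{proposition}\label{pr:Split}---
A splitting $\sigma$ induces isomorphisms of graded $E^*$-algebras
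$H^*(X;\IZ)\otimes E^*\to E^*(X)$, natural in the complex oriented theory $E$.
\end{proposition}

\begin{proof}
The map is the $E^*$-linear extension of $\sigma$ followed by $MU\to E$. Let
$x\in H^k(X;\IZ)$. Since $MU$ is connective, $\sigma(x)$ vanishes on the
$(k-1)$-skeleton. Its image in $E^k(X)$ represents $x\otimes1$ in the
Atiyah--Hirzebruch spectral sequence, whose second term is
$H^*(X;\IZ)\otimes E^*$. So this sequence degenerates, and our map induces an
isomorphism of the graded modules associated to finite filtrations.
\end{proof}

Suppose that $H^*(X;\IZ)$ is generated by the Chern classes of
$\xi_1,\ldots,\xi_r\in K(X)$. Let $\kp=\IZ[c_{a,j}\,|\,1\leq a\leq r,\ j\geq1]$,
and let $s_{a,j}$ be the $j$-th Newton polynomial in $c_{a,1},c_{a,2},\ldots$. We
write $P(\xi)$ for the value of $P\in\kp\otimes\IQ$ on the Chern classes, so that
$s_{a,j}(\xi)=j!\,\ch_j(\xi_a)$. Let $I(\xi)\subset\kp\otimes\IQ$ be the ideal of
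relations. Define derivations of $\kp\otimes\IQ=\IQ[s_{a,j}]$ by
$$L_k(s_{a,j})=j\,s_{a,j+k}.$$
Thus $L_k$ acts on all Chern roots as the vector field $x^{k+1}\,d/dx$.

\begin{proposition}\label{pr:Criterion}---
The following are equivalent:
\begin{enumerate}
\item The ideal $I(\xi)$ is stable under $L_k$ for all $k\geq1$.
\item There is a splitting of $X$ which maps each $c_j(\xi_a)$ to the
Conner--Floyd class $c_j^{MU}(\xi_a)$.
\end{enumerate}
The same holds for $X\times\IC\IP^\infty$ in place of $X$.
\end{proposition}

\begin{proof}
As there is no torsion, the Chern--Dold character embeds $MU^*(X)$ into
$H^*(X;MU^*\otimes\IQ)$. It maps the first Conner--Floyd class of a line bundle
$F$ to $f(c_1(F))$, where $f$ is the exponential of the universal formal group
law. The higher coefficients of $f$ are polynomial generators of
$MU^*\otimes\IQ$. Hence so are the elements $t_k$ determined by
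$$f(x)=\exp\Big(\sum_{k\geq1}t_k\,x^{k+1}\frac{d}{dx}\Big)(x).$$
For $P\in\kp$, the value of $P$ on the Conner--Floyd classes is mapped to
\begin{equation}\label{eq:ChernDold}
\Big(\exp\Big(\sum_{k\geq1}t_kL_k\Big)P\Big)(\xi).
\end{equation}
For $P=s_{a,j}$ this is the splitting principle, and both sides are ring
homomorphisms in $P$.

Condition (2) says that (\ref{eq:ChernDold}) vanishes whenever $P(\xi)=0$. This
clearly follows from (1). Conversely, the coefficient of the monomial $t_k$ in
(\ref{eq:ChernDold}) is $(L_kP)(\xi)$. For $X\times\IC\IP^\infty$ one adjoins a
power series variable and argues in the same way.
\end{proof}

\section{The Hilbert scheme of points}

For a smooth surface $S$ let $\ki$ be the ideal of the universal subscheme
$\Xi\subset S^{[n]}\times S$. For $F\in K(S)$ put
$F^{[n]}=pr_{1!}(\ko_\Xi\otimes pr_2^*F)$.

\begin{theorem}\label{th:Generators}---
If $S$ is projective and simply connected, then $H^*(S^{[n]};\IZ)$ is torsion
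free and generated by the Chern classes of the $F^{[n]}$, $F\in K(S)$.
\end{theorem}

\begin{proof}
We recall the argument of \cite{Markman,Totaro}. The diagonal of $S^{[n]}$ has the
class $c_{2n}(-Rp_*R{\mathcal H}om(\ki_1,\ki_2))$, where $p$ is the projection
along $S$. In this generality the formula is due to Gholampour and Thomas; see
\cite{Totaro}. Decomposing $\ki$ by the K\"unneth formula in $K$-theory, we write
the diagonal as $\sum_ix_i\times y_i$ with $x_i,y_i$ in the subring generated by
these Chern classes. Then $x=\sum_i(\int xy_i)\,x_i$ for every integral class
$x$.
\end{proof}

For the rest of this section $\Gamma\subset SL_2(\IC)$ is a finite group, possibly
trivial, and $S$ is the minimal resolution of $\IC^2/\Gamma$. Then $S^{[n]}$ is a
projective symplectic resolution of $\IC^{2n}/(\Gamma\wr S_n)$. Choose a
$\IC^*$-equivariant resolution $\bar S$ of $\IP^2/\Gamma$ which contains $S$. It
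is a rational surface, so $K(\bar S)$ is spanned by line bundles
$F_1=\ko,F_2,\ldots,F_r$.

\begin{proposition}\label{pr:Open}---
The ring $H^*(S^{[n]};\IZ)$ is torsion free and generated by the Chern classes of
$F_1^{[n]},\ldots,F_r^{[n]}$.
\end{proposition}

\begin{proof}
The invariant open subset $U=S^{[n]}$ of $\bar S^{[n]}$ has compact fixed locus
and contains the limit for $t\to0$ of each of its points. So $U$ and its
complement $Z$ are unions of Bia\l{}ynicki-Birula strata. Let $b$ be the total
dimension of Borel--Moore homology with coefficients in a field. The strata are
affine bundles over the fixed components, whence
$$b(\bar S^{[n]})\leq b(U)+b(Z)\leq b(U^{\IC^*})+b(Z^{\IC^*}).$$
The outer terms are equal by \cite{CG}. Thus the boundary maps vanish, and the
restriction $H^*(\bar S^{[n]})\to H^*(U)$ is surjective over every field. In
particular, $U$ has no odd cohomology over any field, hence no torsion, and the
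restriction is surjective over $\IZ$.
\end{proof}

Let $\gamma_0=1$, let $\gamma_1,\ldots,\gamma_l$ be a basis of $H^2(S;\IQ)$, and
let $\sum_{i,j\geq1}d_{ij}\gamma_i\otimes\gamma_j$ be the class of the diagonal of
$S$. The creation operators $p_m(\gamma)$ of Nakajima and Grojnowski
(\cite{Nakajima}) identify $\bigoplus_nH^*(S^{[n]};\IQ)$ with the polynomial ring
in the variables $p_m(\gamma_i)$, where $m>0$ and $0\leq i\leq l$. Put
$$p(\gamma)=\sum_{m>0}p_m(\gamma)z^{-m},\qquad
Y_i=\sum_{m>0}m\frac{\partial}{\partial p_m(\gamma_i)}z^m,\qquad Y=Y_0,$$
$$T=\sum_{i\geq1}p(\gamma_i)Y_i-\frac12\sum_{i,j\geq1}d_{ij}\,
p(\gamma_i)p(\gamma_j).$$

\begin{theorem}[Lehn, Li--Qin--Wang]\label{th:Operator}---
Let $F$ be a line bundle on $\bar S$ and $j\geq1$. On $H^*(S^{[n]};\IQ)$,
multiplication by $(-1)^jj!\,\ch_j(F^{[n]})$ is the operator
$$M_j(F)=\Coeff\Big(z^0,\ \frac{1}{j+1}\,p(1)\,Y^{j+1}
+\big(T-p(c_1(F))\big)Y^j\Big).$$
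\end{theorem}

\begin{proof}
For $\Gamma=1$ this is \cite{Lehn}, Theorem 4.10. In general we restrict the
following formula of \cite{LQW}, \S4, from $\bar S$ to $S$. Write
$\ch(F^{[n]})=\sum_kG_k(\ch F)$, where $G_k$ is linear and raises the degree by
$2k$. Let $\mathfrak a(z)$ be the Heisenberg field, whose annihilation modes satisfy
$[\mathfrak a_m(\alpha),p_m(\beta)]=-m\int\alpha\beta$, and let $\Delta$ denote the
small diagonals. Then multiplication by $G_k(\gamma)$ is
$$-\frac{1}{(k+2)!}\Coeff\big(z^0,\,{:}\mathfrak a(z)^{k+2}{:}\big)
(\Delta_*\gamma)$$
plus normally ordered products of modes evaluated on $\Delta_*(\epsilon\gamma)$,
where $\epsilon$ is one of $K_{\bar S}$, $K_{\bar S}^2$, $c_2(\bar S)$. Each term
contains a creation operator.

The classes $\epsilon$ vanish on $S$, so the additional terms disappear. As
$H^{>2}(S;\IQ)=0$, so do the terms with three or more creation operators. The
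annihilation part of $\mathfrak a$ acts as $-\sum_{i\geq0}\gamma_iY_i$, and
$\gamma_i\gamma_j=0$ for $i,j\geq1$. Hence $(-1)^kk!\,G_k(\gamma)$ acts as the
constant term of $\frac1{k+1}p(1)Y^{k+1}+TY^k$ if $\gamma=1$, and of
$\frac1{k+1}p(\gamma)Y^{k+1}$ if $\gamma$ has degree $2$. Now use
$\ch_j(F^{[n]})=G_j(1)+G_{j-1}(c_1(F))$.
\end{proof}

\begin{proposition}\label{pr:Commutator}---
For $k\geq1$ the operator
$$D_k=\sum_{m>0}\frac{p_m(1)}{m}\,\Coeff(z^m,Y^{k+1})$$
preserves each $H^*(S^{[n]};\IQ)$ and satisfies $[M_j(F),D_k]=j\,M_{j+k}(F)$.
\end{proposition}

\begin{proof}
The first assertion is clear. Since $[Y,p_m(1)]=mz^m$, we have
$$[Y,D_k]=Y^{k+1},\qquad [Y^j,D_k]=j\,Y^{j+k}.$$
Moreover $D_k$ commutes with $T$ and $p(c_1(F))$, which involve only the other
variables. This settles the second summand of $M_j(F)$. With $\dot Y=z\,dY/dz$,
the first summand is
$$U_j=\sum_{m>0}\frac{p_m(1)}{m}\,\Coeff(z^m,Y^j\dot Y).$$
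Consider the operators $\sum_mp_m(1)h_m$, where the $h_m$ are polynomials in the
coefficients of $Y$. They are closed under the bracket, and each is determined by
its bracket with $Y$. We compute
\begin{align*}
[Y,[U_j,D_k]]&=[Y^j\dot Y,D_k]-[Y^{k+1},U_j]\\
&=(j+k+1)Y^{j+k}\dot Y-(k+1)Y^{j+k}\dot Y\\
&=j\,[Y,U_{j+k}].
\end{align*}
Hence $[U_j,D_k]=j\,U_{j+k}$.
\end{proof}

\begin{proposition}\label{pr:Wreath}---
The space $S^{[n]}$ has a splitting which maps the Chern classes of the
$F_a^{[n]}$ to their Conner--Floyd classes.
\end{proposition}

\begin{proof}
Put $\xi_a=F_a^{[n]}$ and regard classes as multiplication operators on
$H^*(S^{[n]};\IQ)$. By Proposition \ref{pr:Commutator} and the Leibniz rule,
$$[P(\xi),D_k]=(-1)^k(L_kP)(\xi)$$
for all $P\in\kp\otimes\IQ$. Thus $P(\xi)=0$ implies $(L_kP)(\xi)=0$. Apply
Propositions \ref{pr:Open} and \ref{pr:Criterion}.
\end{proof}

\section{Proof of Theorem \ref{th:Main}}

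\begin{proposition}\label{pr:All}---
Every projective symplectic resolution $X\to V/G$ has torsion free cohomology in
even degrees only, and is split.
\end{proposition}

\begin{proof}
The group $G$ is generated by symplectic reflections (\cite{Verbitsky}). Hence
$V/G=V^G\times\prod_iV_i/G_i$ with symplectically irreducible pairs $(V_i,G_i)$.
Restricting $X$ over a general point of the other factors gives a projective
symplectic resolution of $V_i/G_i$. Any two projective symplectic resolutions of
$V/G$ are diffeomorphic, since their universal Poisson deformations are
differentiably trivial and have the same general fibres (\cite{Namikawa}; see
also \cite{BLPW}, \S2.2). We may therefore assume that $(V,G)$ is irreducible, and
we may choose the resolution.

Suppose that $\dim V\neq4$. In these dimensions the irreducible pairs admitting a
projective symplectic resolution have been classified (see \cite{BST} and the
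references there). Either $G=\Gamma\wr S_n$ acts on $(\IC^2)^n$, or $G=S_{n+1}$
acts on two copies of its reflection representation. In the first case we take
$X=S^{[n]}$. In the second we may assume that
$X\times\IC^2={\rm Hilb}^{n+1}(\IA^2_\IC)$. Both cases are covered by
Propositions \ref{pr:Open} and \ref{pr:Wreath}.

If $\dim V=4$, no classification is needed. The space $X$ is homotopy equivalent
to the fibre over the origin, a projective variety of dimension at most $2$. So
$H^4(X;\IZ)$ is free and the higher groups vanish. As $X$ is simply connected
(\cite{Kollar}, Theorem 7.8), $H^1(X;\IZ)=0$ and $H^2(X;\IZ)$ is free. The
Atiyah--Hirzebruch spectral sequence and (\ref{eq:Ktop}) give
$H^3(X;\IZ)=K^1(X)=0$. Finally, $MU^k(X)=H^k(X;\IZ)$ for $k\geq4$. Hence every
graded additive section which preserves the unit is multiplicative.
\end{proof}

When the cohomology has no torsion, the leading terms of degree $2d$ are exactly
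the elements of $H^{2d}(X;\IZ)$ (\cite{AH}). Thus the map $\Theta$ of Proposition
\ref{pr:Lattice} restricts to a ring isomorphism $H^*(X;\IZ)\to\kc(G)$.
Propositions \ref{pr:All} and \ref{pr:Split} now give the isomorphism of Theorem
\ref{th:Main}. For $K$-theory, its component of degree zero is a ring
isomorphism $\kc(G)\to K(X)$.

For $X=\Hilbn$ we may replace $\Theta^{-1}$ by the isomorphism of \cite{LS}, which
maps the alternating character to $c(\ko^{[n]})$. Composing with the splitting of
Proposition \ref{pr:Wreath} proves the last assertion.\qed

\begin{remark}\label{re:Sharp}---
(1) One cannot replace $\kc(G)$ by the integer valued class functions. The
dihedral group $\{\pm1\}\wr S_2$ has two class sums $s,t$ of degree one, and
$s\cup s$, $s\cup t$, $t\cup t$ take only even values. But the resolution
$(T^*\IP^1)^{[2]}$ contains the plane $(\IP^1)^{[2]}$, on which
$c_1(\ko^{[2]})^2$ has degree one.

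(2) Let $E$ be a multiplicative theory whose Atiyah--Hirzebruch spectral sequence
degenerates for all $\Hilbn$. Then $E$ is complex orientable. Indeed, by
\cite{LS} the tautological bundle defines a map of simply connected spaces
$\Hilbn\to BU$ which is an isomorphism on cohomology in degrees at most $n$. So
$\IC\IP^N\to BU$ lifts to $\Hilbn$ for large $n$, and the spectral sequence
degenerates for every $\IC\IP^N$.
\end{remark}

\section{Proof of Theorem \ref{th:Surfaces}}

Let $S$ be projective and simply connected, let $n\geq1$ and $X=S^{[n]}$. For
$F\in K(S)$ put
$$\xi_F=pr_{1!}(\ki\otimes pr_2^*F)=\chi(F)-F^{[n]},$$
and let $\xi$ be the family of these classes for a basis of $K(S)$. We extend the
definition of $L_k$ to $k=0$ and $k=-1$, letting $s_{a,0}$ be the rank of $\xi_a$.
Then $[L_{-1},L_k]=(k+1)L_{k-1}$ for $k\geq0$.

\begin{theorem}[Moreira]\label{th:Virasoro}---
Assume that $p_g(S)=0$. For every $k\geq1$ there are $a_k,b_k\in\kp\otimes\IQ$
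such that
$$\int_X\big(L_kP+a_kL_{-1}P+b_kP\big)(\xi)=0\qquad
\text{for all $P\in\kp\otimes\IQ$.}$$
\end{theorem}

\begin{proof}
These are the Virasoro constraints $\int(R_k+S_k+T_k)P=0$ of \cite{Moreira} for
Hilbert schemes. All cohomology of $S$ is of type $(p,p)$, so $R_k$ maps a
descendent class of degree $2j$ to $j(j+1)\cdots(j+k)$ times the corresponding
class of degree $2(j+k)$. Thus $R_k=L_k$. Moreover $T_k$ is a multiplication
operator, and $S_k$ is a multiplication operator followed by $L_{-1}$.
\end{proof}

The universal ideal, viewed as a family of sheaves, is unique only up to a line
bundle. We therefore consider the classes $\eta_F=\xi_F\boxtimes\ko(1)$ on
$X\times\IC\IP^\infty$. Let $u=c_1(\ko(1))$, and let $\theta\in H^4(X;\IZ)$ be the
class of the locus of subschemes containing a fixed point $o\in S$. For the class
of this point one has
\begin{equation}\label{eq:Point}
\ch_1(\eta_o)=u,\qquad 2\ch_2(\eta_o)=u^2-2\theta.
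\end{equation}
Together with Theorem \ref{th:Generators} this shows that the Chern classes of the
$\eta_F$ generate $H^*(X;\IZ)[u]$.

\begin{proposition}\label{pr:Genus}---
All relations among the Chern classes of the $\eta_F$ hold for their
Conner--Floyd classes if and only if $p_g(S)=0$.
\end{proposition}

\begin{proof}
We use Proposition \ref{pr:Criterion}. Assume first that $p_g=0$. If
$P\in I(\xi)$, then Theorem \ref{th:Virasoro} applied to a product $PQ$ gives
$$\int_X(L_kP+a_kL_{-1}P)(\xi)\,Q(\xi)=0.$$
By Poincar\'e duality $L_kP+a_kL_{-1}P\in I(\xi)$.

Since $P(\eta)=\sum_j\frac{u^j}{j!}(L_{-1}^jP)(\xi)$, the ideal $I(\eta)$ is the
largest subspace of $I(\xi)$ which is stable under $L_{-1}$. Hence
$L_kI(\eta)\subset I(\xi)$ for $k\geq1$, and trivially also for $k=0,-1$. By the
commutator relation, $\sum_{k\geq-1}L_kI(\eta)$ is stable under $L_{-1}$. It is
therefore contained in $I(\eta)$.

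Conversely, assume that $L_1$ induces a derivation $L$ of $H^*(X;\IQ)[u]$. By
(\ref{eq:Point}) we have $Lu=u^2-2\theta$. The vector bundle
$W=(\ko^{[n]}/\ko)\boxtimes\ko(1)$ has rank $n-1$ and class
$p_g\,\ko(1)-\eta_\ko$. Its Newton classes satisfy
$$L\,s_j(W)=j\,s_{j+1}(W)-2p_g\,j\,u^{j-1}\theta.$$
We apply $L$ to the relation $c_n(W)=0$ and then put $u=0$. The universal
identities $L_1c_n=c_1c_n-(n+1)c_{n+1}$ and
$\partial c_n/\partial s_1=c_{n-1}$ give
$$p_g\,\theta\,c_{n-1}(\ko^{[n]})=0.$$
By \cite{Lehn}, Theorem 4.6, the class $\pm n\,c_{n-1}(\ko^{[n]})$ is represented
by the locus of subschemes supported at a single point. On this locus $\theta$ is
the pull-back of $n[o]$ from $S$. So $\pm\theta\,c_{n-1}(\ko^{[n]})$ is the class
of the punctual Hilbert scheme at $o$, which is not zero. Hence $p_g=0$.
\end{proof}

If $p_g=0$, we obtain a splitting of $X$ as the composition
$$H^*(X;\IZ)\lra H^*(X\times\IC\IP^\infty;\IZ)\lra MU^*(X\times\IC\IP^\infty)
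\lra MU^*(X).$$
By Proposition \ref{pr:Split} this proves part (1) of Theorem \ref{th:Surfaces}.

\begin{proof}[Proof of part (2)]
Let $S$ be a K3 surface and $X=S^{[2]}$. Recall that
$H^2(X;\IZ)=H^2(S;\IZ)\oplus\IZ\delta$ with $\delta=-c_1(\ko^{[2]})$, and that this
group generates $H^*(X;\IQ)$. The sum is orthogonal for an even form which extends
the intersection form of $S$ and satisfies $(\delta,\delta)=-2$ and
$$\int abcd=(a,b)(c,d)+(a,c)(b,d)+(a,d)(b,c).$$
Let $e_i$ and $e^i$, $1\leq i\leq22$, be dual bases of $H^2(S;\IZ)$, and let $F$ be
a topological line bundle on $S$ with $c_1(F)=y$. Then
\begin{equation}\label{eq:K3}
\sum_ie_ie^i+2\delta^2=20\,\theta,\qquad
y^2-y\delta=2c_2(F^{[2]})+(y,y)\theta.
\end{equation}
Both identities can be checked on the blow-up of $S\times S$ along the diagonal.
There $\delta$ is the exceptional divisor, $-\delta^2$ is the pull-back of the
diagonal class, $y=y_1+y_2$, $\theta=[o]_1+[o]_2$, and the Chern roots of
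$F^{[2]}$ are $y_1$ and $y_2-\delta$. In particular $\int\theta\delta^2=-1$, and
$w_y=(y^2-y\delta)/2$ is integral.

Suppose that $\zeta:H^*(X;\IZ)\to K(X)$ is a ring isomorphism. The automorphism
$\ch\circ\,\zeta$ of $H^*(X;\IQ)$ preserves the powers of the maximal ideal, that
is, the filtration by degree. By \cite{AH} the associated graded map is an
automorphism of $H^*(X;\IZ)$. After composing $\zeta$ with its inverse we may
assume that
$$\ch\circ\,\zeta=1+D+\text{maps of higher degree},$$
where $D$ raises the degree by $2$ and is necessarily a derivation.

Comparing $1+\zeta(a)$ with a line bundle of class $a$ we find
\begin{equation}\label{eq:Square}
Da\equiv a^2/2\mod H^4(X;\IZ)\qquad\text{for all $a\in H^2(X;\IZ)$.}
\end{equation}
For $b\in H^6(X;\IZ)$ we have $\int Db=\int\ch(\zeta(b))\td(X)$, as $c_1(X)=0$.
This is an integer. So there is a class $v\in H^2(X;\IZ)$ with $\int Db=\int vb$
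for all such $b$.

\medbreak\noindent{\em Claim: For $x,y\in H^2(S;\IZ)$ one has
$\int(Dx)\,y\delta\equiv(x,y)\bmod 2$.}

The number
$$\int(Dx)y^2+2\int(Dy)xy=\int vxy^2=(v,x)(y,y)+2(v,y)(x,y)$$
is even. By (\ref{eq:Square}), $\int(Dy)xy$ lies in $\frac32(y,y)(x,y)+\IZ=\IZ$.
Hence $\int(Dx)y^2$ is even. Again by (\ref{eq:Square}),
$$2\int(Dx)w_y\equiv\int x^2w_y=\tfrac12(x,x)(y,y)+(x,y)^2\equiv(x,y)\mod2.$$
The claim follows from $y\delta=y^2-2w_y$.

\medbreak
Now apply $D$ to the first identity in (\ref{eq:K3}), multiply by $\delta$ and
integrate:
$$2\sum_i\int(De_i)e^i\delta+4\int\delta^2D\delta
=20\Big(\int v\theta\delta-\int\theta\,D\delta\Big).$$
By the claim the sum over $i$ consists of $22$ odd integers, and
$\int\delta^2D\delta$ is an integer by (\ref{eq:Square}), since
$\int\delta^4=12$. So the left hand side is divisible by $4$. But
$\int\theta\,D\delta\in\frac12+\IZ$, so the right hand side is congruent to $2$
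modulo $4$. This is a contradiction.
\end{proof}

\begin{remark}---
If $p_g>0$, Proposition \ref{pr:Genus} excludes only the splitting defined by the
universal sheaf. Other splittings may exist, as they do for $n=1$. We have not
determined for which pairs $(S,n)$ this happens.
\end{remark}

\end{document}
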